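# Suprema of unconditional log-concave processes, and the dual Sudakov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $\mathbb E\sup_{t\in T}\langle t,X\rangle$, up to a universal constant, for every unconditional log-concave vector $X$ and every bounded set $T$. This extends the majorizing measure theorem and the Bernoulli theorem, in convex-hull form, to dependent coordinates. The proof iterates, over all scales, a pointwise form of the clipped triangular transport of Bednorz, Martynek and Meller. A coordinate-free analogue of this step proves the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris for all symmetric log-concave measures.

## 1. Introduction

A random vector $X\in\mathbb R^n$ is *log-concave* if it has a log-concave density. It is *unconditional* if its law is invariant under changes of sign of the coordinates. Write
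$$X_t=\langle t,X\rangle,\qquad b_X(T)=\mathbb E\sup_{t\in T}X_t .$$
We use $\|\cdot\|_p$ for $L_p$ norms and $|\cdot|_p$ for $\ell_p$ norms. The letter $C$ denotes universal constants.

### 1.1. Characterizing the supremum

Define
$$\mathfrak m_X(T)=\inf\Big\{\sup_{k\ge1}\|X_{s_k}\|_{\log(k+2)}:\ T\subset\overline{\operatorname{conv}}\{\pm s_k:k\ge1\}\Big\}.$$
This quantity involves only one-dimensional marginals. Markov's inequality and a union bound give, for any random vector,
$$b_X(T)\le C\,\mathfrak m_X(T).\tag{1}$$

The problem is to reverse (1); see Latała [12]. Talagrand did so for Gaussian vectors [21], where it is a form of the majorizing measure theorem, and for independent coordinates with density proportional to $e^{-|x|^r}$, $r\ge1$ [22]. Bednorz and Latała did so for random signs [3], and Latała and Tkocz for independent coordinates with regularly growing moments [13]. The strongest result to date is that of Hu, Wang and Wu [9], for independent symmetric coordinates with log-concave tails.

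All these results require independence. Extending Talagrand's characterization to dependent log-concave vectors is the problem that motivated the Sudakov conjectures of [11, 16]. For unconditional vectors, comparison with independent exponentials [11, Section 4] reverses (1) up to a factor $\log(n+1)$. Two dimension-free results are recent. Bednorz, Martynek and Meller [4] presented a proof of Sudakov minoration, a single-scale lower bound, for unconditional vectors. Zhang [23] proved the comparison of weak and strong moments for all log-concave vectors. Neither determines $b_X(T)$.

**Theorem A.** *For every unconditional log-concave $X$ in $\mathbb R^n$ and every nonempty bounded $T\subset\mathbb R^n$,*
$$C^{-1}\,\mathfrak m_X(T-T)\le b_X(T)\le C\,\mathfrak m_X(T-T).$$

Applying (1) to a second vector gives a comparison principle. For Gaussian $X$ it is Talagrand's subgaussian comparison theorem.

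**Corollary.** *Let $X$ be unconditional and log-concave. Let $Z$ be any random vector with $\|\langle s,Z\rangle\|_p\le\|\langle s,X\rangle\|_p$ for all $s$ and all $p\ge1$. Then $\mathbb E\|Z\|\le C\,\mathbb E\|X\|$ for every norm on $\mathbb R^n$.*

### 1.2. The dual Sudakov conjecture

Let $X$ have a symmetric log-concave law $\mu$. The centroid body $Z_p(\mu)$ is the convex body with support function $u\mapsto\|X_u\|_p$. Let $M(A,B)$ be the largest number of disjoint translates $x_j+B$ with $x_j\in A$. Mendelson, Milman and Paouris [16] conjectured that
$$M\big(Z_p(\mu),\,C\,\mathbb E\|X\|_K\cdot K\big)\le e^{Cp}\qquad(p\ge1)$$
for every symmetric convex body $K$.

The Gaussian case is the dual Sudakov inequality of Pajor and Tomczak-Jaegermann [18]. For general $\mu$, the conjecture is proved in [16] when $K$ is an ellipsoid and when $p\ge n$. For the cube it is proved there with a loss of $\log\log n$ in the radius and $\log n$ in the exponent. We prove it in full, without unconditionality, and in a stronger small-ball form.

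**Theorem B.** *Let $\mu$ be a symmetric log-concave probability measure, $K$ a symmetric convex body, and $p\ge1$. Then*
$$\mu(z+2K)\ge4^{-p-2}\mu(K)\qquad\text{for all }z\in\tfrac14Z_p(\mu).$$
*Consequently $M(Z_p(\mu),8K)\le4^{p+2}/\mu(K)$, and*
$$M\big(Z_p(\mu),\,16\,\mathbb E\|X\|_K\cdot K\big)\le e^{5p}.$$

We do not prove Theorem A, or the primal Sudakov conjecture, for general log-concave vectors. Since entropy duality holds in $K$-convex spaces [2], Theorem B does give the primal conjecture of [16] with a constant depending only on the $K$-convexity constant of the norm.

### 1.3. Method and credit

The main idea comes from [4]. There, each index receives a joint-tail witness. A clipped triangular transport turns these rare witnesses into a typical gain, and the losses are charged to the entropy of the index.

In [4] clipping is used to prove a concentration inequality, which is applied at one scale. We clip the transport map itself. This inserts a witness into an arbitrary law while at most doubling the other coordinates (Lemma 2), and that operation can be repeated at every scale (Lemma 4). Theorem B is the analogous insertion statement for a norm. Its proof needs no transport, because conditioning on the sum of two copies supplies the missing sign symmetry. No result of [4] is assumed.

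We also borrow posterior resampling from the proof of the spread lemma by Mossel, Niles-Weed, Sun and Zadik [17]; it is used in [8, 23] as well. Proposition 3 is a dependent relative of the selector theorems in [19, 5]. Nets on coordinate subspaces are used as in [9]. The passage to the sum and difference of two copies in Section 6 is modelled on [20].

## 2. Preliminaries

We use Prékopa's theorem, Anderson's inequality [1], Brouwer's theorem, and the following results. Here $\varepsilon$ is a vector of independent symmetric signs.

**(F1) Moment growth** ([14, Proposition 3.8]; see [16, Section 2.2]). A symmetric log-concave real variable satisfies $\|\zeta\|_q\le(q/p)\|\zeta\|_p$ for $1\le p\le q$.

**(F2) Contraction** ([15, proof of Theorem 4.12]). For finite $S$ and $1$-Lipschitz functions $\psi_i$ with $\psi_i(0)=0$,
$$\mathbb E\max_{t\in S}\sum_i\varepsilon_i\psi_i(t_i)\le b_\varepsilon(S).$$

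**(F3) The Bernoulli theorem** ([3], combined with the Gaussian convex-hull theorem [21]). If $T\subset\mathbb R^n$ is finite and $0\in T$, there are vectors $a_k$ with $|a_k|_2^2\le1/\log(k+2)$ such that
$$T\subset C\,b_\varepsilon(T)\big(B_1^n+\overline{\operatorname{conv}}\{\pm a_k\}\big).$$

Interleaving two sequences and using (F1) gives
$$\mathfrak m_X(T_1+T_2)\le4\max\{\mathfrak m_X(T_1),\mathfrak m_X(T_2)\}.\tag{2}$$

We write $\mathcal L$ for a law, $H$ for Shannon entropy, $D$ for relative entropy and $I$ for mutual information. We use the chain rule, data processing, and the variational formula
$$D(\nu\|\rho)=\sup_{F\text{ bounded}}\Big\{\int F\,d\nu-\log\int e^F d\rho\Big\}.\tag{3}$$

Inequalities, products, minima, maxima, absolute values and integer parts of vectors are taken coordinatewise. For $J\subset[n]$, the vector $x_J$ equals $x$ on $J$ and vanishes elsewhere.

In Sections 2–5, $X$ is unconditional and log-concave. Then $X$ has the law of $\varepsilon Y$, where $Y=|X|$ and $\varepsilon$ is independent of $Y$. The law $\lambda$ of $Y$ has a log-concave density $f$ on $\mathbb R_+^n$ that is nonincreasing in each coordinate.

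Theorem A is invariant under diagonal rescaling. We therefore assume that the nonincreasing density of each $Y_i$ equals $1$ at $0+$. Thus $\mathbb P(Y_i<s)\le s$ and $\mathbb EY_i\ge\frac12$. Define the joint-tail cost
$$\phi(v)=-\log\mathbb P(Y\ge v)\in[0,\infty],\qquad v\in\mathbb R^n_+ .$$
It is nondecreasing, and it is convex by Prékopa's theorem. Also $\phi(0)=0$ and $e^{-\phi}$ is continuous.

The following estimates are essentially in [6, 10].

**Lemma 1.**

(a) $\phi(v)\ge|v|_1$.

(b) *If $p\ge1$, $|s|_\infty\le1/p$ and $|s|_2^2\le1/p$, then $\|X_s\|_p\le3$.*

(c) *If $1\le|J|\le p$, then $B=\{x\in\mathbb R^J:\phi(|x|)\le p\}$ is a symmetric convex body in $\mathbb R^J$, and $(\mathbb E\|X_J\|_B^p)^{1/p}\le7$.*

*Proof.* (a) Two-dimensional marginals have bounded densities. Bonferroni's inequalities therefore give $1-\mathbb P(Y\ge sv)=s|v|_1+o(s)$ as $s\downarrow0$. By convexity, $\phi(v)\ge\phi(sv)/s\to|v|_1$.

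(b) Integrating joint tails and using (a) gives $\mathbb E\prod_iY_i^{k_i}\le\prod_ik_i!$. Hence, for $|u|_\infty\le\frac12$,
$$\mathbb E\cosh X_u=\mathbb E\prod_i\cosh(u_iY_i)\le\prod_i(1-u_i^2)^{-1}\le e^{2|u|_2^2}.$$
Take $u=ps/2$ and use $|z|^p\le2(p/e)^p\cosh z$. This yields $\|X_s\|_p\le4e^{-1/2}<3$.

(c) The first assertion follows from (a) and the properties of $\phi$. Convexity gives $\|x\|_B\le1+\phi(|x|)/p$.

Let $V=\lfloor Y_J\rfloor$. Since $\mathbb P(V=v)\le e^{-\phi(v)}$, part (a) gives
$$\mathbb Ee^{\phi(V)/2}\le\sum_{v\in\mathbb Z_+^J}e^{-|v|_1/2}\le e^{|J|}\le e^p .$$
Using $u^p\le(2p/e)^pe^{u/2}$, we get $\|\phi(V)\|_p\le2p$. So $(\mathbb E\|V\|_B^p)^{1/p}\le3$.

Next let $V'=\frac12(\mathbf 1_{\{Y_i\ge1/2\}})_{i\in J}$. Again $\mathbb P(V'=v)\le e^{-\phi(v)}$, so
$$\phi(\tfrac14\mathbf 1_J)\le\phi(\mathbb EV')\le\mathbb E\phi(V')\le H(V')\le p .$$
Thus $\|\mathbf 1_J\|_B\le4$. Finally, use $Y_J\le V+\mathbf 1_J$. ∎

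## 3. Inserting a witness by clipped transport

**Lemma 2.** *Let $D(\nu\|\lambda)<\infty$, and let $w\in\mathbb R_+^n$ satisfy $\phi(2w)<\infty$. There is a coupling $(\xi,Z)$ with $\xi\sim\nu$ such that*
$$w\le Z\le w+2\xi\quad\text{a.s.},\qquad D(\mathcal L(Z)\|\lambda)\le D(\nu\|\lambda)+\phi(2w).$$

*Proof.* We work on $(0,1)^n$ with Lebesgue measure. Call a Borel map $S:(0,1)^n\to\mathbb R_+^n$ *triangular* if each $S_i$ depends only on $u_1,\dots,u_i$ and is nondecreasing in $u_i$. Put
$$\Theta_S=f(S)\prod_i\partial_iS_i,$$
which is defined almost everywhere.

For a nondecreasing function $s$ of one variable and Borel $G\ge0$, one has $\int G(s)s'\le\int G$. Applying this successively in $u_n,\dots,u_1$ gives
$$\mathbb E[G(S)\Theta_S]\le\int G\,d\lambda\qquad(G\ge0).\tag{4}$$
In particular $\mathbb E\Theta_S\le1$, so $\mathbb E\log\Theta_S$ is well defined and nonpositive. Take $G=e^F$ in (4), and apply Jensen's inequality and (3). This gives
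$$D(\mathcal L(S)\|\lambda)\le-\mathbb E\log\Theta_S.\tag{5}$$

Equality holds in (5) when $S$ is the Knothe map [7] of a density $g$, that is, the map of successive conditional quantiles. Indeed, differentiating the identities that define these quantiles gives $g(S)\prod_i\partial_iS_i=1$ a.e. Hence $\Theta_S=(f/g)(S)$.

Let $\xi$ and $\eta$ be the Knothe maps of $\nu$ and of $\lambda(\,\cdot\mid y\ge2w)$. Then
$$\mathbb E\log\Theta_\xi=-D(\nu\|\lambda),\qquad\mathbb E\log\Theta_\eta=-\phi(2w).$$
Define the midpoint and its clipped version,
$$L=\tfrac12(\xi+\eta),\qquad Z=\min(L,\,w+2\xi).$$
Both maps are triangular, and $w\le Z\le w+2\xi$.

Put $a_i=\partial_i\xi_i$ and $b_i=\partial_i\eta_i$. Almost everywhere, $\partial_iL_i=(a_i+b_i)/2$, and $\partial_iZ_i$ equals either $(a_i+b_i)/2$ or $2a_i$. In both cases
$$\partial_iZ_i\cdot\partial_iL_i\ge a_ib_i .$$
Monotonicity and log-concavity of $f$ give $f(Z)f(L)\ge f(L)^2\ge f(\xi)f(\eta)$. Therefore
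$$\Theta_Z\Theta_L\ge\Theta_\xi\Theta_\eta .$$
Take logarithms and expectations, use $\mathbb E\log\Theta_L\le0$, and apply (5) to $Z$. ∎

## 4. Realizing witnesses at all scales

Throughout this section, $S\subset\mathbb R_+^n$ is finite and $|t|_1\le1$ for all $t\in S$. Let $\pi$ be a probability on $S$.

For $t\in S$, rank the coordinates by decreasing $t_i$, breaking ties by index. Let $d_t(J)$ be the largest rank of an element of $J$, with $d_t(\emptyset)=0$. Define the *price* of $J\subset[n]$ by
$$p(J)=p_\pi(J)=-\log\sum_{t\in S}\pi(t)e^{-2d_t(J)} .$$
It is nondecreasing in $J$, and $p(\emptyset)=0$. Exactly $2^{m-1}$ sets have $d_t(J)=m$, for $1\le m\le n$. Hence
$$2|J|\le p(J)\le2n,\qquad\sum_{J\ne\emptyset}e^{-p(J)}\le\frac1{e^2-2}<\frac13 .\tag{6}$$

If a random set $E$ is coupled in any way with $t\sim\pi$, then
$$\mathbb E\,p(E)\le I(t;E)+2\,\mathbb E\,d_t(E).\tag{7}$$
To see this, apply (3) to $\mathcal L(t\mid E=J)$ and $\pi$, with $F(t)=-2d_t(J)$, and average over $J$.

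Define the body of witnesses and its support function:
$$\mathcal K_\pi=\{x\in\mathbb R^n_+:\ \phi(x_J)\le p(J)\text{ for all }J\subset[n]\},\qquad\Gamma_\pi(t)=\max_{x\in\mathcal K_\pi}\langle t,x\rangle .$$
The set $\mathcal K_\pi$ is compact, convex and downward closed.

Fix $\kappa\in(0,1)$ and put $\ell=\log(1/\kappa)$. Let $\delta\in\{0,1\}^n$ have independent coordinates of mean $\kappa$, independent of $Y$, and call its law $\beta$. These selectors will restore the signs in Section 5. Set
$$G_\kappa=\mathbb E\max_{t\in S}\langle t,\delta Y\rangle .$$

**Proposition 3.** *For every $\pi$,*
$$\sum_{t\in S}\pi(t)\Gamma_\pi(t)\le1025\,(G_\kappa+1+\ell).$$

It is essential that the coefficient of $G_\kappa$ does not depend on $\kappa$.

### 4.1. Splitting a witness into scales

For each $t\in S$, round a maximizer in the definition of $\Gamma_\pi(t)$ down to an integer vector $x=x(t)$. Then
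$$\langle t,x\rangle\ge\Gamma_\pi(t)-1,\qquad|x_J|_1\le\phi(x_J)\le p(J)\quad(J\subset[n]).\tag{8}$$

Let $r_k=17^{-k}$ for $k\ge0$. Choose $J_k=J_k(t)$ attaining
$$h_k=\max_{J\subset[n]}\{\langle t,x_J\rangle-r_kp(J)\}.$$
By (8), $h_0=0$. Also $h_k\to\langle t,x\rangle$. Testing $h_{k-1}$ with $J_k$ gives $h_k-h_{k-1}\le16r_kp(J_k)$. Thus, for $t\sim\pi$,
$$\mathbb E\Gamma_\pi(t)\le1+16\sum_{k\ge1}r_kR_k,\qquad R_k:=\mathbb E\,p(J_k(t)).\tag{9}$$

Put
$$P_k(t)=\{i:t_i>r_k/4\},\qquad A_k(t)=J_k(t)\cap P_k(t),\qquad N_k=\mathbb E|P_k(t)|.$$
Summing a geometric series for each coordinate gives
$$\sum_{k\ge1}r_kN_k\le4\cdot\tfrac{17}{16}\,\mathbb E|t|_1\le5.\tag{10}$$

For every $E\subset A_k$,
$$\langle t,x_{A_k\setminus E}\rangle\ge r_k\big(\tfrac34p(J_k)-p(E)\big).\tag{11}$$
Indeed, maximality of $J_k$ gives $\langle t,x_{J_k}\rangle-\langle t,x_E\rangle\ge r_k(p(J_k)-p(E))$, and (8) gives $\langle t,x_{J_k\setminus A_k}\rangle\le r_kp(J_k)/4$.

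### 4.2. Adding one scale

A *state* is a tuple of random elements $(t,W,Y,\delta)$ such that:

- $t\sim\pi$ and $(Y,\delta)\sim\lambda\otimes\beta$;
- $W$ takes finitely many values, and $0\le W\le\delta Y$;
- $t$ and $(Y,\delta)$ are conditionally independent given $W$.

Every state satisfies $\mathbb E\langle t,W\rangle\le G_\kappa$.

**Lemma 4.** *For every state and every $k\ge1$, there is a state $(\tilde t,\tilde W,Y,\delta)$ with*
$$H(\tilde W)\le H(W)+1+2R_k$$
*and*
$$\mathbb E\langle\tilde t,\tilde W\rangle\ge\mathbb E\langle t,W\rangle+\frac{r_k}{16}\Big(\frac{R_k}2-2H(W)-(3+\ell)N_k\Big).$$

*Proof.* **Step 1: the unused magnitudes.** Let $\xi=Y-W\ge0$. Given $W=a$, the law of $(Y,\delta)$ is at most $(\lambda\otimes\beta)/\mathbb P(W=a)$. Since $f(y+a)\le f(y)$ for $y\ge0$, the same bound holds for the conditional law of $(\xi,\delta)$. By conditional independence,
$$\mathbb E\,D\big(\mathcal L(\xi,\delta\mid t,W)\,\|\,\lambda\otimes\beta\big)\le H(W).$$

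**Step 2: insertion.** Put $A=A_k(t)$ and $w=x(t)_A/8$. Convexity and (8) give $\phi(2w)\le p(J_k(t))/4$. Apply Lemma 2 conditionally on each of the finitely many values of $(t,W,\delta)$. We obtain $Z$ with
$$w\le Z\le w+2\xi.\tag{12}$$
By the chain rule,
$$\mathbb E\,D\big(\mathcal L(Z,\delta\mid t,W)\,\|\,\lambda\otimes\beta\big)\le H(W)+R_k/4 .$$

Let $\delta'=\max(\delta,\mathbf 1_A)$. For fixed $A$, this map sends $\beta$ to a measure bounded by $\kappa^{-|A|}\beta$. Data processing therefore gives
$$\mathbb E\,D\big(\mathcal L(Z,\delta'\mid t,W)\,\|\,\lambda\otimes\beta\big)\le H(W)+R_k/4+\ell N_k .$$
The left side is at least $I(t;Z,\delta'\mid W)$. Also $I(t;W)\le H(W)$. So the observation $O=(W,Z,\delta')$ satisfies
$$I(t;O)\le2H(W)+R_k/4+\ell N_k.\tag{13}$$

**Step 3: resampling.** Draw $t^*$ from $\mathcal L(t\mid O)$, independently of everything else given $O$. Then $(t^*,O)$ and $(t,O)$ have the same law. Put
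$$A^*=A_k(t^*),\qquad E=A^*\cap A,\qquad z=x(t^*)_{A^*\setminus A},\qquad\tilde W=W+z/16 .$$
By the equality of laws, almost surely $Z_i\ge x_i(t^*)/8$ and $\delta_i'=1$ for all $i\in A^*$. For $i\notin A$, we have $\delta_i'=\delta_i$ and, by (12), $Z_i\le2\xi_i$. Hence on $A^*\setminus A$ we have $\delta_i=1$ and $\xi_i\ge x_i(t^*)/16$. It follows that $\tilde W\le\delta Y$.

**Step 4: charging the overlap to entropy.** The variables $t^*$ and $t$ are conditionally independent given $O$, and $E$ is a subset of $A_k(t)$. Therefore
$$I(t^*;E)\le I(t^*;t)+H(E\mid t)\le I(t;O)+N_k .$$
Moreover $E\subset P_k(t^*)$, which is an initial segment in the ranking for $t^*$. So $d_{t^*}(E)\le|P_k(t^*)|$. By (7) and (13),
$$\mathbb E\,p(E)\le2H(W)+R_k/4+(3+\ell)N_k .$$
Now (11), applied to $t^*$, gives
$$\mathbb E\langle t^*,z\rangle\ge r_k\big(R_k/2-2H(W)-(3+\ell)N_k\big).$$
Since $W$ is part of $O$, we have $\mathbb E\langle t^*,W\rangle=\mathbb E\langle t,W\rangle$. Thus $(t^*,\tilde W)$ has the required gain.

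**Step 5: the new state.** By (6),
$$\sum_{v\in\mathbb Z_+^n}e^{-p(\operatorname{supp}v)}2^{-|v|_1}=\sum_Je^{-p(J)}\le2 .$$
Both $p(\operatorname{supp}z)$ and $|z|_1$ are at most $p(J_k(t^*))$. Gibbs' inequality gives
$$H(z)\le\log2+\mathbb E\,p(\operatorname{supp}z)+(\log 2)\,\mathbb E|z|_1\le1+2R_k .$$
This proves the entropy bound, because $H(\tilde W)\le H(W)+H(z)$.

Finally, draw $\tilde t$ from $\mathcal L(t^*\mid\tilde W)$, independently of everything else given $\tilde W$. This restores conditional independence, and $(\tilde t,\tilde W)$ has the law of $(t^*,\tilde W)$. ∎

### 4.3. Proof of Proposition 3

Start with $W_0=0$ and $t$ independent of $(Y,\delta)$. Apply Lemma 4 for $k=1,\dots,m$, obtaining $W_1,\dots,W_m$. Then
$$H(W_{k-1})\le\sum_{1\le j<k}(1+2R_j).$$
Since $\sum_{k>j}r_k=r_j/16$,
$$2\sum_{k=1}^mr_kH(W_{k-1})\le\frac18\sum_{j=1}^mr_j(1+2R_j)\le1+\frac14\sum_{j=1}^mr_jR_j .$$
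Adding the gains and using (10), we get
$$16\,G_\kappa\ge\frac14\sum_{k=1}^mr_kR_k-1-5(3+\ell).$$
Let $m\to\infty$. Then $\sum_kr_kR_k\le64G_\kappa+64+20\ell$, and (9) completes the proof. ∎

## 5. Proof of Theorem A

We first express a witness body through linear functionals.

**Lemma 5.** *In the setting of Section 4, for each $\pi$ there are finitely many vectors $s_k$ with $\|X_{s_k}\|_{\log(k+2)}\le14$ and*
$$\langle t,|y|\rangle\le2\,\Gamma_\pi(t)\max_k|\langle s_k,y\rangle|\qquad(t\in S,\ y\in\mathbb R^n).$$

*Proof.* For $J\ne\emptyset$, let $B_J=\{y\in\mathbb R^J:\phi(|y|)\le p(J)\}$. Choose a $\frac12$-net $\Sigma_J$ of the polar body $B_J^\circ\subset\mathbb R^J$, in its own norm, with $|\Sigma_J|\le5^{|J|}\le e^{p(J)}$. Then
$$\|y_J\|_{B_J}\le2\max_{s\in\Sigma_J}|\langle s,y\rangle| .$$
If $\|y_J\|_{B_J}\le1$ for all nonempty $J$, then $|y|\in\mathcal K_\pi$. By homogeneity, the union of these nets satisfies the stated inequality.

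List the nets one after another, in order of increasing $p(J)$. If $s_k$ comes from $\Sigma_J$, then (6) gives
$$ke^{-2p(J)}\le\sum_{J'\ne\emptyset}|\Sigma_{J'}|e^{-2p(J')}\le\tfrac13 .$$
So $\log(k+2)\le\log(3k)\le2p(J)$. Lemma 1(c) gives $\|X_{s_k}\|_{p(J)}\le7$, and (F1) finishes the proof. ∎

**Proposition 6.** *For every finite nonempty $U\subset\mathbb R^n$,*
$$\mathfrak m_X(U)\le C\Big(\max_{u\in U}|u|_1+b_X(U)\Big).$$

*Proof.* By scaling, assume that $\max_U|u|_1\le1$ and $b_X(U)\le1$. Let $S=\{|u|:u\in U\}$. Applying (F2) conditionally on $Y$ gives $b_X(S)\le1$. For a value of $\kappa$ to be chosen, put
$$\Lambda=1025(G_\kappa+1+\ell).$$

*There is a $\pi$ with $\Gamma_\pi(t)\le\Lambda$ for every $t\in S$.* The prices of nonempty sets are positive and continuous in $\pi$. If $p_{\pi'}\ge\theta p_\pi$ with $0<\theta\le1$, then $\theta\mathcal K_\pi\subset\mathcal K_{\pi'}$ by convexity of $\phi$. Thus $\Gamma_\pi(t)$ is continuous in $\pi$. If the claim failed, then
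$$\pi\longmapsto\left(\frac{(\Gamma_\pi(t)-\Lambda)_+}{\sum_{s\in S}(\Gamma_\pi(s)-\Lambda)_+}\right)_{t\in S}$$
would be a continuous self-map of the simplex. By Brouwer's theorem it would have a fixed point $\pi$. That $\pi$ is supported on $\{t:\Gamma_\pi(t)>\Lambda\}$, contradicting Proposition 3.

Fix such a $\pi$, and take $(s_k)$ from Lemma 5. For $u\in U$ and all $y$,
$$|\langle u,y\rangle|\le\langle|u|,|y|\rangle\le2\Lambda\max_k|\langle s_k,y\rangle|.$$
By separation, $U\subset2\Lambda\operatorname{conv}\{\pm s_k\}$. Together with (1), this gives
$$\mathfrak m_X(U)\le28\Lambda,\qquad\mathbb E\max_{t\in S}\langle t,Y\rangle\le C_1\Lambda,\tag{14}$$
where $C_1\ge1$ is universal and independent of $\kappa$.

*It remains to bound $\Lambda$.* The variables $\delta_i-\kappa$ are independent, centered, and lie in $[-1,1]$. We can therefore couple $\delta$ with independent symmetric signs so that $\mathbb E(\varepsilon_i\mid\delta)=\delta_i-\kappa$, with $(\varepsilon,\delta)$ independent of $Y$. Jensen's inequality gives
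$$G_\kappa\le\kappa\,\mathbb E\max_{t\in S}\langle t,Y\rangle+b_X(S)\le\kappa C_1\Lambda+1 .$$
Choose $\kappa=1/(2050\,C_1)$. Then $\Lambda\le\Lambda/2+1025(2+\ell)$. Since $\Lambda$ is finite, $\Lambda\le C$. Now use (14). ∎

*Proof of Theorem A.* By symmetry, $b_X(T-T)=2b_X(T)$. So the upper bound is (1).

For the lower bound, we may assume that $T$ has at least two points. The symmetric compact convex set $\overline{\operatorname{conv}}(T-T)$ has a finite subset $T_0\ni0$ such that $T-T\subset2\operatorname{conv}T_0$. It suffices to show that $\mathfrak m_X(T_0)\le Cb_X(T_0)$. Normalize so that $b_X(T_0)=1$.

Since $\mathbb EY_i\ge\frac12$, Jensen's inequality and (F2) give $b_\varepsilon(T_0)\le2$. Take $(a_k)$ from (F3). Let $a_k'$ be obtained from $a_k$ by deleting the coordinates of modulus greater than $1/\log(k+2)$. Then
$$|a_k-a_k'|_1\le\log(k+2)\,|a_k|_2^2\le1 .$$
With $Q=\overline{\operatorname{conv}}\{\pm a_k'\}$, we obtain
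$$T_0\subset C_2(B_1^n+Q)$$
for a universal $C_2$. Lemma 1(b) gives $\mathfrak m_X(Q)\le3$.

For each $t\in T_0$, choose $q(t)\in C_2Q$ with $|t-q(t)|_1\le C_2$. Let $U=\{t-q(t):t\in T_0\}$. By (1),
$$b_X(U)\le b_X(T_0)+C_2b_X(Q)\le C .$$
Proposition 6 gives $\mathfrak m_X(U)\le C$. Since $T_0\subset U+C_2Q$, inequality (2) yields $\mathfrak m_X(T_0)\le C$. ∎

## 6. Proof of Theorem B

Now $\mu$ is any probability measure with an even log-concave density $g$. We replace translates of the orthant by translates of $2K$, and consider the witness body
$$\mathcal D=\{z\in\mathbb R^n:\ \mu(z+2K)\ge4^{-p-2}\mu(K)\}.$$
The function $z\mapsto\mu(z+2K)$ is continuous, and it is log-concave by Prékopa's theorem. So $\mathcal D$ is closed and convex. By separation, $\frac14Z_p(\mu)\subset\mathcal D$ will follow if $\mathcal D$ meets every half-space
$$\mathcal H_u=\{z:\langle u,z\rangle\ge\tfrac14\|X_u\|_p\},\qquad u\ne0 .$$

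Let $X,X'$ be independent with law $\mu$, and put
$$S=\frac{X+X'}2,\qquad V=\frac{X-X'}2 .$$
Given $S=s$, the density of $V$ is proportional to $g(s+v)g(s-v)$. This function is even and log-concave in $v$. Anderson's inequality says that such a law gives a symmetric convex set at least as much mass as any of its translates. Hence
$$\mathbb P(X\in K\mid S)=\mathbb P(V\in K-S\mid S)\le\mathbb P(V\in K\mid S).\tag{15}$$

Fix $u\ne0$. By symmetry, the Paley–Zygmund inequality and (F1),
$$\mathbb P\big(X'_u\ge\tfrac12\|X_u\|_p\big)\ge\frac12(1-2^{-p})^2\Big(\frac{\|X_u\|_p}{\|X_u\|_{2p}}\Big)^{2p}\ge\frac{4^{-p}}8 .$$
Also $\mathbb P(X\in K,\ X_u\ge0)=\mu(K)/2$. These two events are independent, and together they imply $S\in\mathcal H_u$. Therefore
$$
\begin{aligned}
4^{-p-2}\mu(K)&\le\mathbb P(X\in K,\ S\in\mathcal H_u)\\
&\le\mathbb P(V\in K,\ S\in\mathcal H_u)\\
&\le2\,\mathbb P(X-X'\in2K,\ X'\in\mathcal H_u)\\
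&=2\int_{\mathcal H_u}\mu(z+2K)\,d\mu(z).
\end{aligned}
$$
The second line is (15). For the third, if $S\in\mathcal H_u$ then at least one of $X,X'$ lies in $\mathcal H_u$, and the event $\{V\in K\}$ is unchanged when they are exchanged.

Since $\mu(\mathcal H_u)\le\frac12$, the average of $\mu(z+2K)$ over $\mathcal H_u$ with respect to $\mu$ is at least $4^{-p-2}\mu(K)$. So $\mathcal D$ meets $\mathcal H_u$. This proves the first assertion.

If $x_j\in Z_p(\mu)$ and the sets $x_j+8K$ are disjoint, then so are the sets $x_j/4+2K$. Each of the latter has measure at least $4^{-p-2}\mu(K)$. Hence
$$M(Z_p(\mu),8K)\le4^{p+2}/\mu(K).$$
Finally, apply this to the body $2\,\mathbb E\|X\|_K\cdot K$, which has measure at least $\frac12$ by Markov's inequality. The resulting bound is $32\cdot4^p\le e^{5p}$. ∎
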